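\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\db}{\bar\partial}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\lt}{(\!(t)\!)}

\title{Rational points, monodromy and motivic wave front sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The action of monodromy on the cohomology of a smooth projective variety over $\C\lt$ does not decide whether the variety has a rational point.

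In this article we prove that the monodromy itself does, for smooth complete intersections of every dimension and multidegree. The existence of a $\C\lt$-point depends only on the conjugacy class defined by the variety in the fundamental group of the complement of the discriminant. In particular it is a deformation invariant of degenerations. For a family which is smooth outside a normal crossings divisor, the soluble locus is given by a Presburger condition on contact orders. Its motivic wave front set is therefore conormal to the divisor, whatever the singularities of the total space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A guiding principle of microlocal analysis (\cite{Hormander}, \cite{KS}) is that the singularities of a proper direct image lie over the discriminant. In complex geometry more is true. Away from the discriminant, the cohomology of the fibres is a local system, determined by its monodromy. Where the discriminant has normal crossings, the microsupport of the extension by zero of this local system is conormal to the strata. The singular fibres play no role in this statement.

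Wave front sets were carried over to $p$-adic fields by Heifetz \cite{Heifetz}, and to $k\lt$ by Raibaut \cite{Raibaut}, in the framework of Cluckers and Loeser \cite{CL}. Aizenbud and Drinfeld \cite{AD}, and then Aizenbud and Cluckers \cite{AC}, proved that $p$-adic distributions of algebraic origin have wave front sets in a finite union of conormal bundles. The submanifolds which occur are produced by resolution of singularities. One would like to know whether the discriminant and the monodromy suffice to describe them, as in the complex setting.

The first direct image to consider is the set of parameters whose fibre has a rational point. Over $K=\C\lt$, a rational point is a section of a degeneration. The question is then whether a section can disappear when the degeneration is deformed and its general fibres stay smooth. Hensel's lemma does not answer it, since it covers only deformations which are small for the $t$-adic topology. Toroidalization, as used by Denef in \cite{Denef}, describes the soluble parameters only after blowing up the base, along centres which depend on the total space.

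Cohomology gives partial information. By the trace formula of Nicaise and Sebag \cite{NS} (see also Hrushovski and Loeser \cite{HL}), there is a rational point if the Lefschetz number of the monodromy is not zero. However the cubic $x_1^3+tx_2^3+t^2x_3^3=0$ has no $K$-point, although its monodromy is a translation and acts trivially on cohomology. For curves of genus at least two, the mapping class of the monodromy determines the multiplicities of the special fibre, by work of Matsumoto and Montesinos \cite{MM}. In higher dimension, Pieloch \cite{Pieloch} proved by symplectic methods that a morphism from a projective manifold onto $\mathbb P^1$ with at most one singular fibre has a section.

In this article we settle the question for complete intersections. Let $\Sigma$ be the space of complex systems of forms of given degrees which define a smooth complete intersection. A system $F\in\Sigma(K)$ gives a conjugacy class $\mu(F)$ in $\pi_1(\Sigma)$. We prove that \emph{if $\mu(F^0)=\mu(F^1)$, then $F^0$ has a non-trivial zero over $K$ if and only if $F^1$ has one} (Theorem \ref{main}). There is no restriction on the dimension, on the degrees or on the reduction modulo $t$. To our knowledge this is new in higher dimension even for hypersurfaces, and even as a statement of deformation invariance. We do not prove it for arbitrary smooth projective varieties (see Remark \ref{limits}).

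In section \ref{s:ci} we define the monodromy and recall Hensel's lemma. In section \ref{s:milnor} we replace a complete intersection by a Milnor fibre of its cone. We show in section \ref{s:comp} that a rational point produces irreducible components, with poles of arbitrarily high order, in spaces of approximate $K$-points of the Milnor fibre (Proposition \ref{component}). In section \ref{s:cr} we introduce a Cauchy--Riemann equation along a homotopy of loops. We prove that a system without rational point forces its solutions to lose their poles of high order (Proposition \ref{neck}). In section \ref{s:main} a degree argument shows that these two facts are incompatible when the monodromies agree. In section \ref{s:wf} we deduce deformation invariance (Corollary \ref{log}) and the bound on the motivic wave front set (Theorem \ref{wf}).

A homotopy of loops has no meaning over $K$, so the proof has to leave algebraic geometry. It is modelled on continuation maps in Floer theory. Floer theory of the monodromy was related to resolutions and arcs by McLean \cite{McLean} and by Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN}, and applied to equimultiplicity by Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. The approximation of loops by Laurent polynomials goes back to Conley and Zehnder \cite{CZ} and Givental \cite{Givental}. Lemma \ref{mono} is a convexity inequality in the manner of Agmon and Nirenberg \cite{AN}. No result of Floer theory is used.

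\section{Complete intersections over $\C\lt$}\label{s:ci}

\subsection{Notations}
We write $K=\C\lt$ and $\cO=\C[[t]]$. The order of a vector is the least order of its entries. We fix integers $n>c\geq1$ and $d_1,\dots,d_c\geq 1$, and we put $d=\max d_i$.

Let $V$ be the space of systems $F=(F_1,\dots,F_c)$ of complex forms in $n$ variables with $\deg F_i=d_i$. Let $\Sigma\subset V$ be the Zariski open set of those $F$ such that $dF(x)$ is onto at every zero $x\neq0$ of $F$. A system $F\in\Sigma(K)$ is \emph{soluble} if it has a zero in $K^n\setminus\{0\}$. The symbol $|\cdot|$ always denotes a Hermitian norm, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

\subsection{Monodromy}
Let $F\in\Sigma(K)$. Some polynomial $\Delta$ vanishing on $V\setminus\Sigma$ satisfies $\Delta(F)\neq0$. If $F'$ has convergent coefficients and agrees with $F$ to high order, then $\Delta(F')$ has the same leading term as $\Delta(F)$. Hence $F'(t)\in\Sigma$ for small $t\neq 0$. This holds uniformly along the segment joining two such approximations, which justifies the following definition.

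\begin{defn}
The \emph{monodromy} $\mu(F)$ is the free homotopy class in $\Sigma$ of the loop $\theta\mapsto F'(re^{i\theta})$, for $F'$ as above and $r>0$ small.
\end{defn}

\subsection{Two classical facts}

\begin{lem}[Hensel]\label{hensel}
Let $F\in\Sigma(K)$ have coefficients in $\cO$. There is an integer $h\geq0$ with the following properties.
\begin{enumerate}
\item If $u$ is a vector over a valued extension of $K$ with $\ord u=0$ and $\ord F(u)>h$, then some $c\times c$ minor of $dF(u)$ has order at most $h$.
\item Let $u_0\in\cO^n$ satisfy $\ord u_0=0$ and $\ord F(u_0)>h$, and put $J=dF(u_0)$. Then $t^h\cO^c\subset J\cO^n$, and there is a polynomial map $q$ over $\cO$ such that
\[
F(u_0+t^{h+1}w)=F(u_0)+t^{h+1}J\,(w+tq(w)).
\]
\item Every $F'\equiv F \bmod t^{2h+1}$ lies in $\Sigma(K)$, and is soluble if and only if $F$ is.
\end{enumerate}
\end{lem}

\begin{proof}
By the Nullstellensatz, the ideal of $\cO[x]$ generated by the $F_i$ and the minors contains $t^hx_j^N$ for all $j$ and suitable $h$ and $N$. This gives (1). By Cramer's rule $JJ'=t^h$ for a matrix $J'$ over $\cO$, and (2) follows from Taylor's formula.

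The map $w\mapsto w+tq(w)$ is a bijection of $\cO^n$, and an automorphism of each affine space $(\cO/t^N)^n$. So $F$ is soluble if and only if $F\equiv0 \bmod t^{2h+1}$ has a solution of order $0$. Property (1) holds for $F'$ with the same $h$, and (3) follows.
\end{proof}

\begin{lem}[Tsen, Lang \cite{Lang}]\label{tsen}
If $\sum d_i<n$, every $F\in\Sigma(K)$ is soluble.
\end{lem}

\begin{proof}
By Lemma \ref{hensel} we may assume that $F$ has coefficients in $\C[t]$. A zero of degree at most $N$ in $t$ is given by $N\sum d_i+O(1)$ homogeneous equations in $n(N+1)$ unknowns. For $N$ large they have a non-trivial solution.
\end{proof}

\section{Milnor fibres of the cone}\label{s:milnor}

\subsection{Lifting of loops}
Let $\tS\subset\Sigma\times\C^c$ be the set of pairs $(F,y)$ such that $y$ is a regular value of $F:\C^n\to\C^c$. We identify such a pair with the polynomial map $G=F-y$.

By homogeneity, when $F$ stays in a compact subset of $\Sigma$ and $x$ is a critical point of $F$ tending to infinity, $F(x)$ tends to infinity. The complement of $\tS$ is therefore closed and constructible, so $\tS$ is Zariski open. The projection $\tS\to\Sigma$ is smooth, and its fibres are non-empty and connected.

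We use the following result of Nori \cite[Lemma 1.5]{Nori}. A smooth surjective morphism $X\to Y$ of smooth connected complex varieties, with connected fibres, is a topological fibre bundle over a dense Zariski open set $Y^\circ$. Moreover, for $s\in Y^\circ$ the sequence $\pi_1(X_s)\to\pi_1(X)\to\pi_1(Y)\to1$ is exact. We denote by $\Sigma^\circ$ such an open set for $\tS\to\Sigma$.

\begin{lem}\label{lift}
Let $F$ be a smooth map from $\{0<|t|\leq1\}$ to $\Sigma^\circ$. Let $\omega$ be a loop in $\tS$ whose projection is freely homotopic in $\Sigma$ to $\theta\mapsto F(e^{i\theta})$. Then $F$ has a smooth lift $(F,y)$ to $\tS$ whose restriction to $|t|=1$ is freely homotopic to $\omega$.
\end{lem}

\begin{proof}
As the fibres are connected, the loop $F(e^{i\theta})$ lifts to a loop $\omega'$. By the exact sequence, $\omega$ is freely homotopic to the product of $\omega'$ and a loop in the fibre over $F(1)$. Homotopy lifting over $\Sigma^\circ$ deforms this product to a lift of $F(e^{i\theta})$, and extends that lift to the punctured disc. Since $\tS$ is open, $y$ can be made smooth.
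\end{proof}

In general the function $y$ cannot be chosen holomorphic.

\subsection{Horizontal vector fields}
When $dF(x)$ is onto and $b\in\C^c$, we denote by $R_F(x)b$ the solution $v$ of $dF(x)v=b$ of least norm. For $F\in\Sigma$ and $\dot F\in V$ we put
\[
\eta(F,\dot F)=\max\{|R_F(x)\dot F(x)| : F(x)=0,\ |x|=1\}.
\]

\begin{lem}\label{tube}
Let $Q\subset\tS$ be compact. There are $\delta>0$ and $C$ such that, for $(F,y)\in Q$ and $|F(x)-y|\leq\delta$, the map $dF(x)$ is onto and $|R_F(x)|\leq C$. For every $\epsilon>0$ there is $C_\epsilon$ such that, for the same $F$ and $x$ and for $|\dot F|\leq1$,
\[
|R_F(x)\dot F(x)|\leq(\eta(F,\dot F)+\epsilon)|x|+C_\epsilon .
\]
\end{lem}

\begin{proof}
Surjectivity holds for small $\delta$ because $\tS$ is open. The estimates are then clear for bounded $x$. As $|x|\to\infty$, the unit vector $u=x/|x|$ satisfies $F(u)\to0$ uniformly. We have $dF_i(x)=|x|^{d_i-1}dF_i(u)$ and $R_F(x)\dot F(x)=|x|\,R_F(u)\dot F(u)$. Both estimates follow by compactness.
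\end{proof}

Along an algebraic arc these vector fields are small.

\begin{lem}\label{small}
Let $F\in\Sigma(K)$ have coefficients in $\C[t]$. There are $y\in\C[t]^c$, an integer $m\geq1$ and $\beta>0$ such that, with $G=F-y$, the following holds for all small $t\neq0$.
\begin{enumerate}
\item We have $\eta(F,t\partial_tF)\leq|t|^\beta$.
\item If $|G(x)|\leq|t|^m$, then $dF(x)$ is onto and $|R_F(x)(t\partial_tG)(x)|\leq|t|^\beta\langle x\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be as in Lemma \ref{hensel}. The set $t^{h+1}\C^c$ is Zariski dense in $K^c$, so it contains a regular value $y$ of $F$ over $\overline K$. The ideal of $\cO[x]$ generated by the $G_i$ and the minors of $dF$ then contains some $t^{h'}$. We take $m>\max(h,h')$.

A semialgebraic function of $|t|$ which tends to $0$ is eventually bounded by a positive power of $|t|$. So if (2) fails, the curve selection lemma gives convergent Laurent series $t(\sigma)\neq 0$ and $x(\sigma)$ with the following properties as $\sigma\to0^+$. We have $t\to0$ and $|G(x)|\leq|t|^m$. Moreover, either $dF(x)$ is never onto, or $|R_F(x)(t\partial_tG)(x)|/\langle x\rangle$ stays away from $0$.

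We work in the valued extension $\C(\!(\sigma)\!)$ of $K$, with $\ord t=1$. Put $g=G(x)$, so that $\ord g\geq m$. The derivation $\vartheta=t\,d/dt$ satisfies $\ord(\vartheta z-(\ord z)z)>\ord z$ for $z\neq 0$. By the chain rule,
\begin{equation}\label{chain}
(t\partial_tG)(x)=\vartheta g-dF(x)\,\vartheta x .
\end{equation}

Suppose that $\ord x\geq0$. Some minor of $dF(x)$ has order at most $h'$, so $dF(x)$ has a right inverse with entries of order at least $-h'$. As $\ord\vartheta x>0$, the right side of \eqref{chain} equals $dF(x)v$ with $\ord v>0$.

Suppose that $\nu=\ord x<0$. Write $x=\lambda u$ with $\ord u=0$. Then $\ord F(u)\geq\ord F(x)>h$. So $dF(u)$ has a right inverse with entries of order at least $-h$, and so has $dF(x)$. Write $\vartheta x=\nu x+x'$ with $\ord x'>\nu$. By Euler's identity, $dF(x)x=(d_iF_i(x))_i$, which has order greater than $h$. Hence the right side of \eqref{chain} equals $dF(x)v$ with $\ord v>\nu$.

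In both cases $dF(x)$ is onto and $|v|=o(\langle x\rangle)$ along the curve, a contradiction. For (1) we argue in the same way with a curve on which $F(x)=0$ and $|x|=1$. There $(t\partial_tF)(x)=-dF(x)\vartheta x$ and $\ord\vartheta x>0$.
\end{proof}

\section{Components of spaces of approximate solutions}\label{s:comp}

Let $F$, $G$ and $m$ be as in Lemma \ref{small}. We denote by $L_{[p,q]}$ the space of Laurent polynomials $\sum_{j=p}^qx_jt^j$ with $x_j\in\C^n$. For $N\geq m+da$ we consider the affine variety
\[
Z_{a,N}=\{x\in L_{[-a,N]} : \ord G(x)>m\}.
\]
The condition $\ord G(x)>m$ is unchanged when terms of degree greater than $N$ are added to $x$.

\begin{prop}\label{component}
Suppose that $F$ is soluble and that $\sum d_i\geq n$. Let $a'\geq a\geq 2h+1$ and $N\geq m+da'$. Then $Z_{a',N}$ has an irreducible component $\Gamma$ which is contained in $L_{[-a,N]}$ and on which the coefficient $x_{-a}$ is not identically zero.
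\end{prop}

\begin{proof}
For $a\leq b\leq a'$, let $Y_b$ be the set of points of $Z_{a',N}$ of order $-b$. Write such a point as $x=t^{-b}u$, with $u=u_0+t^{h+1}w$ and $\deg u_0\leq h$. The condition on $x$ says that $F(u)$ lies in the coset
\[
(t^{bd_i}y_i)_i+\Lambda_b,\qquad \Lambda_b=\bigoplus_i t^{bd_i+m+1}\cO .
\]
This coset is contained in $t^{2h+1}\cO^c$. In particular $\ord F(u_0)>h$, and Lemma \ref{hensel}(2) applies with $J=dF(u_0)$.

By that lemma, for given $u_0$ there is a solution $w$ if and only if $F(u_0)\in t^{h+1}J\cO^n$. In that case the solutions form, in the coordinate $w+tq(w)$, an affine subspace of codimension
\[
\dim_\C (t^{h+1}J\cO^n/\Lambda_b)=b\sum d_i+c(m-h)-\dim_\C(\cO^c/J\cO^n).
\]
The set of admissible $u_0$ is constructible and independent of $b$, and so is its finite partition according to $\dim_\C(\cO^c/J\cO^n)$. This set is not empty, since $F$ is soluble. The vector $w$ has $n(N+b-h)$ coordinates. Therefore $Y_b$ is not empty, and
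\[
\dim Y_b=\Big(n-\sum d_i\Big)b+\text{a constant independent of } b .
\]
In particular $\dim Y_b\leq\dim Y_a$.

Let $\Gamma$ be the closure of a component of $Y_a$ of largest dimension. A component of $Z_{a',N}$ containing $\Gamma$ has its generic point in some $Y_b$ with $b\geq a$. Its dimension is thus at most $\dim\Gamma$, so it is equal to $\Gamma$.
\end{proof}

\section{A Cauchy--Riemann equation on cylinders}\label{s:cr}

\subsection{Frequency of a loop}
Let $\T=\mathbb R/2\pi\Z$. We denote by $H^\alpha$ the Sobolev spaces of maps from $\T$ to $\C^n$. For $x=\sum x_je^{ij\theta}$ in $H^{1/2}$ we put
\[
\|x\|^2=\sum|x_j|^2,\qquad M=1+\|x\|^2,\qquad A=\frac1M\sum j|x_j|^2 .
\]
The \emph{frequency} $A$ will play the role of the valuation. If $b\geq 0$ is an integer, the inequality $A\geq-b$ means that $\sum(j+b)|x_j|^2\geq-b$. Hence
\begin{equation}\label{negative}
A\geq-b\quad\Longrightarrow\quad\sum_{j<-b}|x_j|^2\leq b+\sum_{j>-b}(j+b)|x_j|^2 .
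\end{equation}
On a cylinder with coordinates $(s,\theta)$ we put $\db=\partial_s+i\partial_\theta$. Its kernel consists of the holomorphic functions of $e^{s+i\theta}$.

\begin{lem}\label{mono}
Let $x:[s_0,s_1]\to H^{1/2}$ be continuous, with $v=\db x$ square integrable. Put $\varepsilon(s)=\|v(s)\|/M(s)^{1/2}$. Then
\[
A(s_1)\geq A(s_0)-\int_{s_0}^{s_1}\varepsilon^2
\qquad\text{and}\qquad
\Big|\frac12\log\frac{M(s_1)}{M(s_0)}-\int_{s_0}^{s_1}A\Big|\leq\int_{s_0}^{s_1}\varepsilon .
\]
\end{lem}

\begin{proof}
The equation reads $\dot x_j=jx_j+v_j$. By truncation and passage to the limit, we may assume that finitely many modes occur. A direct computation gives $\dot M=2AM+2\operatorname{Re}\sum\langle x_j,v_j\rangle$ and
\[
M\dot A=2A^2+2\sum(j-A)^2|x_j|^2+2\operatorname{Re}\sum(j-A)\langle x_j,v_j\rangle\geq-\|v\|^2 .
\]
Both inequalities follow by integration.
\end{proof}

\subsection{Cylinders and solutions}

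\begin{defn}
A \emph{cylinder} of length $T$ is a continuous map $G=(F,y)$ from $[0,T]\times\T$ to $\tS$ which is smooth over each interval of a finite subdivision of $[0,T]$. Its \emph{velocity} is
\[
v(s,\theta,x)=-R_F(x)(\db G)(x),
\]
where $\db$ acts on the coefficients of $G$. For $\delta$ so small that $v$ is defined on $\{|G(x)|\leq\delta\}$, a \emph{$\delta$-solution} is a continuous map $x:[0,T]\to H^{2/3}$ such that $|G(x)|\leq\delta$ everywhere and $\db x=v(s,\theta,x)$.
\end{defn}

Cylinders can be concatenated, and we denote by $\overline{\mathcal C}$ the cylinder $\mathcal C$ traversed backwards. Elements of $H^{2/3}$ have absolutely convergent Fourier series, so a solution is continuous. Since $\db x$ is bounded, $x$ is locally of class $W^{1,2}$ in the interior. The chain rule then gives
\begin{equation}\label{holo}
\db\,(G(x))=(\db G)(x)+dF(x)\,\db x=0 .
\end{equation}

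\subsection{Solutions over an insoluble system}
In this subsection $F\in\Sigma(K)$ has coefficients in $\C[t]$ and is \emph{not} soluble. We assume given a smooth function $y$ such that $(F(t),y(t))\in\tS$ for $0<|t|\leq1$. For $\tau\geq1$, let $\mathcal C_\tau$ be the cylinder of length $2\tau$ given by
\[
(s,\theta)\longmapsto(F(t),y(t)),\qquad t=\exp(|s-\tau|-\tau+i\theta).
\]
It goes down from the unit circle to the circle $|t|=e^{-\tau}$ and comes back. We have $\db F=-2t\partial_tF$ on its first half, and $\db F=0$ on its second half.

\begin{lem}\label{gain}
There are $\tau\geq1$, $\delta_1>0$ and $M_0\geq1$ with the following property. Every $\delta_1$-solution over $\mathcal C_\tau$ with $M\geq M_0$ throughout satisfies $A(2\tau)\geq A(0)+1$.
\end{lem}

\begin{proof}
Take $\tau=k$, an integer at least $3$. Below, $C$, $C'$ and $C''$ do not depend on $k$. By Lemmas \ref{tube} and \ref{small}(1), there are $\delta_k>0$ and $C_k\geq1$ such that, on $\{|G(x)|\leq\delta_k\}$, we have $|F(x)|\leq C_k$ and
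\[
|v|\leq(Ce^{-\beta s}+1/k)|x|+C_k\quad(s\leq k),\qquad |v|\leq C_k\quad(s\geq k).
\]
Suppose that the lemma fails. Then for each $k$ there is a $\delta_k$-solution $x$ with $M\geq(kC_k)^2$ throughout and $A(2k)<A(0)+1$. For this solution, $\varepsilon\leq Ce^{-\beta s}+2/k$ on the first half and $\varepsilon\leq1/k$ on the second. So $\int\varepsilon^2\leq C'$. By Lemma \ref{mono}, all the values of $A$ lie between $A(0)-C'$ and $A(0)+1+C'$. Choose an integer $j$, depending on $k$, such that $0\leq A-j\leq C''$ throughout.

On the second half we regard $x$ as a function of $t$, for $e^{-k}\leq|t|\leq1$. We put
\[
z_k=M(2k)^{-1/2}\,t^{-j}x,\qquad \rho(s)=M(2k)^{-1/2}\,|t|^{-j}M(s)^{1/2}.
\]
The second inequality of Lemma \ref{mono} gives $|t|^{C''}/3\leq\rho\leq3$. Moreover
\[
\|z_k\|^2=\rho^2(1-1/M),\qquad\|\db z_k\|=\rho\varepsilon\leq3/k,\qquad
|F_i(z_k)|=(\rho M^{-1/2})^{d_i}|F_i(x)|\leq3/k .
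\]
By elliptic regularity, the sequence $(z_k)$ is bounded in $W^{1,2}$ on compact subsets of the punctured disc. A subsequence converges locally in $L^2$, and almost everywhere, to a holomorphic map $z$ with $F(z)=0$. The lower bound on $\rho$ shows that $z\neq0$. The upper bound shows that the $L^2$ means of $z$ on circles are bounded, so $z$ is holomorphic at $0$. Thus $F$ is soluble, a contradiction.
\end{proof}

We fix $\tau$, $\delta_1$ and $M_0$. By Lemma \ref{tube}, after decreasing $\delta_1$, there is $C_1$ such that $|v|\leq C_1\langle x\rangle$ on $\{|G(x)|\leq\delta_1\}$. We put $E_1=2\tau C_1^2$.

\begin{prop}\label{neck}
There is an integer $a_1\geq0$ with the following property. Consider a $\delta_1$-solution over the concatenation of $k$ copies of $\mathcal C_\tau$. If $A\geq-(k-1)$ at the beginning, then $A\geq-a_1$ at the end. The integer $a_1$ does not depend on $k$.
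\end{prop}

\begin{proof}
By Lemma \ref{mono}, $A$ decreases by at most $E_1$ within one copy. Call a copy \emph{small} if $M<M_0$ somewhere on it. Across any other copy, $A$ increases by at least $1$. So if none of the first $k-1$ copies is small, then $A\geq-E_1$ at the end.

Otherwise let $i$ be the last index less than $k$ of a small copy, and let $s$ be a time in that copy with $M(s)<M_0$. Since $M(s+1)\geq1$, Lemma \ref{mono} gives
\[
\int_s^{s+1}A\geq-\tfrac12\log M_0-C_1 .
\]
So $A$ is at least this number at some time in copy $i$ or $i+1$. After that time, $A$ loses at most $E_1$ in each of the copies $i$, $i+1$ and $k$, and it gains across the others. Any integer $a_1\geq\frac12\log M_0+C_1+3E_1$ has the required property.
\end{proof}

\section{Monodromy and rational points}\label{s:main}

\begin{thm}\label{main}
Let $F^0,F^1\in\Sigma(K)$ satisfy $\mu(F^0)=\mu(F^1)$. Then $F^0$ is soluble if and only if $F^1$ is soluble.
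\end{thm}

\begin{proof}
Suppose that $F^0$ is soluble and that $F^1$ is not. By Lemma \ref{tsen} we have $\sum d_i\geq n$. We shall travel from $F^0$ to $F^1$ and back, and pose a boundary value problem along the way. Proposition \ref{neck} will show that it has no solution, and a degree argument will show that it has one.

\medskip
\noindent\textbf{Step 1. The cylinders.}
We multiply both systems by the same power of $t$ and apply Lemma \ref{hensel}(3). We may then assume that they have coefficients in $\C[t]$. The polynomial approximations of $F^1$ to a given order are Zariski dense, so we may also assume that $F^1\in\Sigma^\circ(K)$.

Let $G^0$, $m$ and $\beta$ be given by Lemma \ref{small} for $F^0$. We replace $t$ by a small positive multiple of $t$. Then, for $0<|t|\leq1$, we have $F^1(t)\in\Sigma^\circ$, and the conclusion of Lemma \ref{small}(2) holds whenever $|G^0(x)|\leq2c_0|t|^m$. Here $c_0>0$ is a constant.

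Lemma \ref{lift} gives a lift $(F^1,y^1)$ and a cylinder $\mathcal H$ from the loop $G^0(e^{i\theta})$ to the loop $(F^1,y^1)(e^{i\theta})$. Let $\mathcal C_\tau$, $\delta_1$, $E_1$ and $a_1$ be attached to $(F^1,y^1)$ as in section \ref{s:cr}. For $0<r<1/2$, let $\mathcal D_r$ be the cylinder $G^0(re^{s+i\theta})$, with $0\leq s\leq\log(1/r)$. For an integer $k$ to be chosen, let $\mathcal B$ be the concatenation $\mathcal D_r\mathcal H\,\mathcal C_\tau^k$, and let $S$ be its length. For $0\leq\kappa\leq S$, let $\mathcal B_\kappa$ be the restriction of $\mathcal B$ to $[0,\kappa]$, followed by the reverse of this restriction. Thus
\[
\mathcal B_S=\mathcal D_r\,\mathcal H\,\mathcal C_\tau^{2k}\,\overline{\mathcal H}\,\overline{\mathcal D_r}.
\]

We put $\delta=c_0r^m$. For $r$ small, the velocities are defined on $\{|G(x)|\leq2\delta\}$ and satisfy there $|v|\leq\varepsilon_0(s)\langle x\rangle$. We can take $\varepsilon_0=0$ on $\mathcal D_r$, $\varepsilon_0=2|t|^\beta$ on $\overline{\mathcal D_r}$, $\varepsilon_0=C_1$ on $\mathcal C_\tau$, and a constant on $\mathcal H$ and $\overline{\mathcal H}$. Hence there is an integer $E_0$, independent of $r$ and $k$, which bounds $\int\varepsilon_0^2$ on $\mathcal D_r\mathcal H$ and on $\overline{\mathcal H}\,\overline{\mathcal D_r}$.

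\medskip
\noindent\textbf{Step 2. The boundary conditions.}
Let $h$ be attached to $F^0$ by Lemma \ref{hensel}. We choose integers, in this order, with
\[
a_2=a_1+E_0,\qquad a>\max(a_2,2h),\qquad k>a+E_0,\qquad a'\geq a+2E_0+2kE_1,\qquad N_0\geq m+da'.
\]
Let $\Gamma\subset Z_{a',N_0}$ be the component given by Proposition \ref{component} for $G^0$. Choose a smooth point $u^*$ of $\Gamma$ which lies on no other component and satisfies $u^*_{-a}\neq0$. Choose a linear map $\ell:L_{[-a',N_0]}\to\C^{\dim\Gamma}$ which is bijective on the tangent space of $\Gamma$ at $u^*$. Finally choose a closed ball $B\subset L_{[-a',N_0]}$, centred at $u^*$, on which $u_{-a}$ does not vanish and such that
\begin{equation}\label{isolated}
\{u\in B\cap Z_{a',N_0} : \ell(u)=\ell(u^*)\}=\{u^*\}.
\end{equation}
None of these choices depends on $r$.

Each $\mathcal B_\kappa$ begins and ends at the loop $G^0(re^{i\theta})$. Accordingly we attach to a loop $x$ the Laurent series $\tilde x(t)=\sum x_j(t/r)^j$. We write
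\[
\tilde x=\tilde x^-+u+\tilde x^+,
\]
where $u\in L_{[-a',N_0]}$, the exponents of $\tilde x^-$ are less than $-a'$, and those of $\tilde x^+$ are greater than $N_0$. We impose the following conditions, where $T=2\kappa$.
\begin{itemize}
\item[(I)] At $s=0$, we have $\tilde x^-=0$ and $u\in\Gamma$.
\item[(II)] At $s=T$, we have $\tilde x^+=0$, $u\in B$ and $\ell(u)=\ell(u^*)$.
\end{itemize}
By (I) we have $A(0)\geq-a$. By Lemma \ref{mono} and the choice of $a'$, it follows that
\begin{equation}\label{lower}
A(s)\geq-a'\quad\text{for all } s,
\end{equation}
as soon as $\|\db x\|\leq\varepsilon_0M^{1/2}$. From now on, $\tilde x^\pm$ and $u$ refer to the time $T$.

\medskip
\noindent\textbf{Step 3. A priori estimates.}
We claim that the following holds for $r$ small enough.
\begin{itemize}
\item[(a)] Every $\delta$-solution over any $\mathcal B_\kappa$ which satisfies (I) and (II) has $|G(x)|\leq\delta/2$ everywhere, and has $u$ in the interior of $B$.
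\item[(b)] There is no such solution for $\kappa=S$.
\end{itemize}
In this step the implied constants do not depend on $r$, on $\kappa$ or on the solution.

By (II), we have $x_j(T)=O(r^j)$ for $-a'\leq j\leq N_0$, and $x_j(T)=0$ for $j>N_0$. By \eqref{lower} and \eqref{negative}, we get $\sum_{j<-a'}|x_j(T)|^2=O(r^{-2a'})$. The Cauchy--Schwarz inequality then gives $\tilde x^-=O(r)$ on $|t|=1$.

By \eqref{holo}, the function $g=G(x)$ is holomorphic in $e^{s+i\theta}$. By (I), its Fourier coefficients of index at most $m$ vanish at $s=0$. Hence they vanish for all $s$, and $g$ extends holomorphically to the disc bounded by the circle $s=T$.

Consider the function $\tilde g(t)=G^0(\tilde x^-+u)$. It is holomorphic for $|t|>r$, with boundary value $g(T,\cdot)$ on $|t|=r$. So it extends to an entire function which vanishes at $0$ to order greater than $m$. On $|t|=1$ it is equal to $G^0(u)+O(r)$. This has two consequences.

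First, the Schwarz lemma gives $g(T,\cdot)=O(r^{m+1})$. By the maximum principle $g=O(r^{m+1})$ everywhere, which is at most $\delta/2$ for $r$ small. Secondly, the coefficients of $G^0(u)$ of degree at most $m$ are $O(r)$. By \eqref{isolated}, these coefficients have no common zero on the compact set $\{u\in\partial B:\ell(u)=\ell(u^*)\}$. So $u\notin\partial B$ for $r$ small. This proves (a).

Now let $\kappa=S$. At the end of $\mathcal D_r\mathcal H$ we have $A\geq-a-E_0$. By Proposition \ref{neck}, we have $A\geq-a_1$ at the end of $\mathcal C_\tau^{2k}$. Hence $A(T)\geq-a_2$. Since $a>a_2$, \eqref{negative} gives $x_{-a}(T)=O(r^{-a_2})$, that is, $u_{-a}=O(r^{a-a_2})$. For $r$ small this is impossible, because $|u_{-a}|$ is bounded below on $B$. This proves (b).

We fix $r$ so that (a) and (b) hold. We also require that $|G^0(u^*)|<\delta$ on $|t|=r$, which is possible since $\ord G^0(u^*)>m$.

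\medskip
\noindent\textbf{Step 4. Finite-dimensional approximation.}
Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Put $\hat v=\chi(|G(x)|/\delta)\,v$, extended by zero to all $x\in\C^n$. For $N\geq\max(a',N_0)$ we consider the ordinary differential equation
\begin{equation}\label{galerkin}
\dot x_j=jx_j+\hat v(s,\cdot,x)_j\qquad(|j|\leq N)
\end{equation}
for trigonometric polynomials $x$ of degree at most $N$. Its right side is piecewise continuous in $s$, locally Lipschitz in $x$, and of linear growth. So its solutions exist on $[0,T]$, and they depend continuously on $\kappa$ and on the initial value.

Call a solution of \eqref{galerkin} \emph{admissible} if it satisfies (I) and (II) and if $|G(x)|\leq\delta$ everywhere. We bound admissible solutions independently of $N$ and $\kappa$.

They satisfy \eqref{lower}. So $M(T)$ is bounded, by \eqref{negative} and (II). By \eqref{lower} and the second inequality of Lemma \ref{mono}, $M(s)$ is then bounded for all $s$. Hence $\|\hat v\|$ is bounded. The boundary conditions give
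\[
x_j(s)=\int_0^se^{j(s-s')}\hat v_j\,ds'\quad(j<-a),\qquad
x_j(s)=-\int_s^Te^{j(s-s')}\hat v_j\,ds'\quad(j>N_0).
\]
We have $|j|^{3/4}e^{-|j|\sigma}\leq\sigma^{-3/4}$ for $\sigma>0$, and the right side is integrable at $0$. So $x(s)$ is bounded in $H^{3/4}$. By the equation, $\dot x(s)$ is bounded in $H^{-1/4}$.

Consider a sequence of admissible solutions with $N\to\infty$. By interpolation and the Arzel\`a--Ascoli theorem, it has a subsequence along which $\kappa$ converges and $x(s)$ converges in $H^{2/3}$, uniformly in $s$. In particular the convergence is uniform in $(s,\theta)$. The limit is a $\delta$-solution which satisfies (I) and (II).

By (a), it follows that for $N$ large every admissible solution satisfies the open conditions
\begin{equation}\label{open}
\max|G(x)|<\delta,\qquad u\in B\setminus\partial B .
\end{equation}
By (b), it follows that for $N$ large there is no admissible solution with $\kappa=S$. We fix such an $N$.

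\medskip
\noindent\textbf{Step 5. The degree.}
Let $\Gamma'\to\Gamma$ be a resolution of singularities which is an isomorphism over the smooth locus. The complex manifold $P=\Gamma'\times L_{[N_0+1,N]}$ maps properly onto the set of initial values allowed by (I). Solving \eqref{galerkin} gives a continuous family of maps
\[
\Psi_\kappa:P\longrightarrow\C^{\dim\Gamma}\times L_{[N_0+1,N]},\qquad \Psi_\kappa=(\ell(u-u^*),\tilde x^+),
\]
between oriented manifolds of the same dimension.

Let $\Omega\subset[0,S]\times P$ be the open set defined by \eqref{open}. By Step 4, the zeros of $\Psi$ in $\Omega$ are exactly the points which give admissible solutions. These form a closed set on which $M(0)$ is bounded, hence a compact set. So the Brouwer degree at $0$ of $\Psi_\kappa$ on the slice $\Omega_\kappa$ is defined, and it does not depend on $\kappa$.

For $\kappa=S$ there is no zero, so the degree is $0$. For $\kappa=0$ the final value is the initial value. By \eqref{isolated} and the choice of $r$, there is then exactly one zero in $\Omega_0$, namely $(u^*,0)$. The map $\Psi_0$ is a local biholomorphism at this point, so the degree is $1$. This contradiction proves the theorem.
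\end{proof}

\begin{cor}
The set of degrees of the finite extensions of $K$ over which $F$ has a non-trivial zero depends only on $\mu(F)$. So do the index of the variety $F=0$ and the least degree of a closed point on it. If $\mu(F)^k$ is trivial, there is a zero over $\C(\!(t^{1/k})\!)$.
\end{cor}

\begin{proof}
The only extension of $K$ of degree $k$ is $\C(\!(t^{1/k})\!)$. The system $F(t^k)$ has monodromy $\mu(F)^k$. A constant system is soluble and has trivial monodromy.
\end{proof}

\begin{rem}\label{limits}
The statement of Theorem \ref{main} makes sense for any smooth projective family, and we leave that case open. Our proof uses twice that the fibres are complete intersections. Their cones have smooth Milnor fibres. These fibres are cut out by independent equations, which gives \eqref{holo}.
\end{rem}

\section{The motivic wave front set of the soluble locus}\label{s:wf}

\subsection{Families with normal crossings discriminant}
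Let $z\mapsto F_z$ be a holomorphic map from a neighbourhood of $0$ in $\C^q$ to $V$. We assume that $F_z\in\Sigma$ whenever $z$ is close to $0$ and $z_1\cdots z_l\neq0$. Nothing is assumed about the other fibres.

\begin{cor}\label{log}
Let $z\in(t\cO)^q$ with $z_1\cdots z_l\neq0$. The solubility of $F_z$ over $K$ depends only on $(\ord z_1,\dots,\ord z_l)$.
\end{cor}

\begin{proof}
Truncating $z$ at a high order does not change $\mu(F_z)$. In a product of discs and punctured discs, a loop is determined up to homotopy by its winding numbers. We conclude by Theorem \ref{main}.
\end{proof}

For $l=1$, the same argument applies to the arcs $(t,z_2,\dots,z_q)$, where $z_2,\dots,z_q$ are small complex constants. So in a holomorphic family of degenerations of smooth complete intersections, either every member has a local section or none has.

\subsection{The wave front set}
We now assume that $F_z$ is polynomial in $z$, and we work over the base field $k=\C$. For a field $L\supset\C$, we put
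\[
\mathcal S(L)=\{z\in(tL[[t]])^q : z_1\cdots z_l\neq0 \text{ and } F_z \text{ has a non-trivial zero over } \overline L\lt\}.
\]

We recall from \cite{Raibaut} that a locally integrable constructible function defines a definable distribution. Its wave front set $\WF_{\Lambda_{\mathfrak n}}$ is relative to the group $\Lambda_{\mathfrak n}$ of elements with angular component $1$ and order divisible by $\mathfrak n$. A point $(z^0,\xi^0)$ lies outside it when the distribution vanishes on the test functions $1_{B(z',\rho')}E(\,\cdot\mid\lambda\xi)$ in the following range. The ball $B(z',\rho')$ lies in a fixed ball around $z^0$, the covector $\xi$ lies in a fixed ball around $\xi^0$, and $\lambda\in\Lambda_{\mathfrak n}$ has order less than a continuous definable function of $(z',\rho')$.

\begin{thm}\label{wf}
There is a Presburger set $\Pi\subset\Z_{>0}^l$ such that, for every $L$,
\[
\mathcal S(L)=\{z\in(tL[[t]])^q : (\ord z_1,\dots,\ord z_l)\in\Pi\}.
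\]
In particular $\mathcal S$ is a definable subassignment. For every $\mathfrak n\geq1$ we have
\[
\WF_{\Lambda_{\mathfrak n}}(1_{\mathcal S})\subset\{(z,\xi) : z_i\xi_i=0\ \text{ for } i\leq l,\quad \xi_i=0\ \text{ for } i>l\}.
\]
The right side is the union of the conormal bundles of the strata of $z_1\cdots z_l=0$ and of the zero section.
\end{thm}

\begin{proof}
For $L=\C$ the set $\Pi$ is given by Corollary \ref{log}. It is definable in $\C\lt$ in the Denef--Pas language. By the elimination of valued field quantifiers \cite{Pas}, it is a Presburger set. By the same theorem, $\overline L\lt$ is an elementary extension of $\C\lt$. This gives the description of $\mathcal S(L)$.

Let $(z^0,\xi^0)$ lie outside the right side. There is an index $i$ such that $\xi^0_i\neq0$, and such that $z^0_i\neq0$ if $i\leq l$. On a small ball around $z^0$, the function $1_{\mathcal S}$ does not depend on the coordinate $z_i$. On a small ball around $\xi^0$, we have $\ord\xi_i=\ord\xi_i^0$. By Fubini's theorem, the integral of $1_{\mathcal S}E(z\mid\lambda\xi)$ over $B(z',\rho')$ has the factor
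\[
\int_{\ord(z_i-z_i')\geq\rho'}E(\lambda\xi_iz_i)\,dz_i .
\]
By \cite[Proposition 7.3.1]{CL}, this factor vanishes for $\ord\lambda<1-\rho'-\ord\xi_i^0$. This bound is a continuous definable function of $(z',\rho')$.
\end{proof}

\begin{cor}\label{padic}
Suppose that $F_z$ has coefficients in $\Z[z]$. Let $p$ be a large enough prime, and let $K_p$ be either $\overline{\mathbb F}_p\lt$ or the maximal unramified extension of $\mathbb Q_p$. Let $z\in K_p^q$ satisfy $\ord z>0$ and $z_1\cdots z_l\neq0$. Then $F_z$ has a non-trivial zero over $K_p$ if and only if $(\ord z_1,\dots,\ord z_l)\in\Pi$.
\end{cor}

\begin{proof}
The assertion is a first-order sentence without parameters, and it holds in $\C\lt$. The Ax--Kochen--Ershov principle transfers it to $K_p$ for large $p$.
\end{proof}

\begin{rem}
Some primes must be excluded in Corollary \ref{padic}. In characteristic $p$, the binary form $z_1(x_1^p-x_1x_2^{p-1})-z_2x_2^p$ is non-singular whenever $z_1\neq0$. Over $\overline{\mathbb F}_p\lt$ it is soluble for $z=(t^2,0)$, but not for $z=(t^2,t)$.
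\end{rem}

\end{document}
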